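\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbf{B}}
\newcommand{\Pres}{\mathbf{Pr}_k}
\newcommand{\Vect}{\mathbf{Vect}_k}
\newcommand{\Bimod}{\mathbf{Bimod}_k}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\KL}{\mathit{KL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
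\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\title[Non-compact once-extended 3D TQFTs]{All non-compact once-extended 3D TQFTs are Kerler--Lyubashenko theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the once-extended 3-dimensional TQFTs which are defined on non-compact bordisms and take values in locally presentable linear categories. They correspond to families of finite, not necessarily semisimple, modular tensor categories, each with a square root of its anomaly. Finiteness, rigidity and non-degeneracy are all deduced from the topology. This answers a question of Lagiotis, and extends the classification of Bartlett--Douglas--Schommer-Pries--Vicary beyond the semisimple case. The proof does not need a finite presentation of the bordism bicategory.
\end{abstract}

\maketitle
\tableofcontents

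\section{Introduction}

Once-extended 3-dimensional topological quantum field theories (TQFTs) with values in linear categories are classified by semisimple modular tensor categories. This is the theorem of Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV15}, for which Lim \cite{Lim} has recently given a proof that avoids Cerf theory.

Lyubashenko \cite{Lyu} and Kerler--Lyubashenko \cite{KL} showed that much of the Reshetikhin--Turaev construction survives for modular tensor categories which are not semisimple, such as those coming from small quantum groups. By the theorem just quoted, the resulting extended theories cannot be defined on all bordisms. Their natural domain is the \emph{non-compact} bordism bicategory \cite{Lur,Lag}, in which each component of a 3-dimensional bordism must have non-empty incoming boundary.

The problem of matching extended TQFTs with non-semisimple modular tensor categories goes back to Kerler \cite[\S8]{Oht}. For the non-compact bordism bicategory it was posed by Lagiotis \cite[\S1.3]{Lag}, with finite linear categories or bimodules as the target. He expected the answer to involve a generalised kind of modular category, in which only the projective objects need have duals.

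We solve this problem for the bicategory $\Pres$ of all locally presentable linear categories, which contains both of these targets. Write $\B^{\mathrm{or}}$ for the non-compact oriented bordism bicategory, and $\B^{\mathrm{sig}}$, $\B^{\mathrm{csig}}$ for its signature and componentwise signature extensions. A \emph{representation} of one of these is a symmetric monoidal functor to $\Pres$. From now on, modular tensor categories are finite but need not be semisimple. Our first result is that no generalised notion is needed.

\begin{thmA}[Theorem \ref{thm:circle}]\label{thmA:circle}
Let $Z$ be a representation of $\B^{\mathrm{csig}}$. There is a set-indexed family $(\C_i)_{i\in I}$ of modular tensor categories with
\[ Z(S^1)\simeq\prod_{i\in I}\Ind(\C_i) \]
as balanced braided monoidal categories.
\end{thmA}

The second is that this family determines the theory, up to choices of sign.

\begin{thmA}[\S\ref{ss:classify}]\label{thmA:classify}
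\leavevmode
\begin{enumerate}
\item Representations of $\B^{\mathrm{csig}}$ are classified by families $(\C_i,\delta_i)_{i\in I}$, where $\C_i$ is a modular tensor category and $\delta_i$ is a square root of its anomaly.
\item Representations of $\B^{\mathrm{sig}}$ are classified by a scalar $\delta\in k^\times$ together with a family of modular tensor categories of anomaly $\delta^2$.
\item Representations of $\B^{\mathrm{or}}$ are classified by families of modular tensor categories of anomaly $1$.
\end{enumerate}
In each case every representation is equivalent to an extended Kerler--Lyubashenko theory (Construction \ref{constr:kl}).
\end{thmA}

Each classification is an equivalence of 2-groupoids. A 1-morphism of families is a bijection of the indexing sets together with ribbon equivalences between corresponding members, and it must preserve the scalars. A 2-morphism is a family of monoidal natural isomorphisms. The classification for the usual smaller targets follows.

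\begin{thmA}[\S\ref{ss:classify}]\label{thmA:targets}
Theorem \ref{thmA:classify} holds unchanged for the target of linear categories and bimodules. For finitely cocomplete (or finite) linear categories and right exact functors, one obtains exactly the finite families. For Cauchy-complete linear categories and linear functors, one obtains exactly the finite families of semisimple categories.
\end{thmA}

\subsection{Non-semisimple extended TQFTs}

The direction from categories to field theories has been studied by several authors. Kerler and Lyubashenko \cite{KL} built an extended theory for connected surfaces. De Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel \cite{DGGPR} used modified traces to obtain an unextended TQFT on admissible decorated bordisms, and Hofer and Runkel \cite{HR} proved that its state spaces glue to a modular functor. De Renzi extended this TQFT to circles, first with an admissibility condition on surfaces \cite{DR21} and recently without it \cite{DR26}. Lagiotis \cite{Lag} defined a representation of a finitely presented bicategory which is conjecturally equivalent to $\B^{\mathrm{sig}}$.

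We therefore claim no novelty for the existence of these theories. We include a short construction because the classification needs one on undecorated bordisms, with values in $\Pres$, and with the structure on the circle identified.

In the other direction, we know of no earlier classification of non-compact extended 3-dimensional TQFTs. The closest results concern modular functors, which see diffeomorphisms of surfaces but no other bordisms. Brochier and Woike \cite{BW} classified these in terms of factorisation homology. Woike \cite{Woi} showed that the circle category is modular when the modular functor is reflection equivariant relative to a rigid duality. In Theorem \ref{thmA:circle}, the category $Z(S^1)$ is not assumed to be rigid, finite, or even abelian.

\subsection{The method of classification}

We follow the strategy introduced by Lim \cite{Lim} in the semisimple case. First, a theory is constructed directly, by filling the corners of a bordism with labelled ribbons and applying an invariant which is already known to be well-defined. Second, an arbitrary theory is compared with the constructed one. The comparison requires generators for the bordism bicategory, but not a complete set of relations. This matters here, since the presentation proposed in \cite{Lag} is conjectural.

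In \cite{Lim}, the algebraic half of the comparison is supplied by \cite{BDSV15}. That analysis rests on semisimplicity, which comes from the 0-handle, and the 0-handle is exactly what we have discarded. Our replacement, in \S\ref{s:circle}, is the main new part of the paper. The remaining handles force certain functors to preserve infinite products, and we show that this produces enough dualisable objects. Non-degeneracy of the braiding then comes from a point-pushing map on the twice-holed torus.

\subsection{Overview of this paper}

In \S\ref{s:setup} we fix the source and target, and list the relations between bordisms that we use. In \S\ref{s:kl} we construct the extended Kerler--Lyubashenko theories. Theorem \ref{thmA:circle} is proved in \S\ref{s:circle}, and Theorems \ref{thmA:classify} and \ref{thmA:targets} in \S\ref{s:classify}.

\subsection{Notations and conventions}

The field $k$ is algebraically closed, of any characteristic, and $\Vect$ is the category of all $k$-vector spaces. For a vector space $V$ and an object $X$ of a cocomplete linear category, $V\cdot X$ is their tensor product. Juxtaposition of 1-morphisms is composition, read from right to left. We suppress coherence isomorphisms, and use the terminology of \cite{EGNO} for tensor categories.

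\section{The source and target bicategories}\label{s:setup}

\subsection{The non-compact bordism bicategory}

We use the model of the signature extension from \cite{Lim,LimHalf}. For a compact surface $\Sigma$, let $\ol\Sigma$ be the closed surface obtained by capping its boundary circles with discs.

\begin{defn}
The symmetric monoidal bicategory $\B=\B^{\mathrm{csig}}$ has:
\begin{itemize}
\item Objects: finite sets $S$, standing for the 1-manifolds $S\times S^1$.
\item 1-morphisms: oriented 2-dimensional bordisms $\Sigma$, with a disjoint union of handlebodies $H_\Sigma$ bounded by $\ol\Sigma$.
\item 2-morphisms $\Sigma\to\Sigma'$: oriented bordisms with corners $M$, with product vertical boundary, such that \emph{every component of $M$ meets $\Sigma$}. Each component carries an integer \emph{weight}, and $M$ is taken up to diffeomorphism relative to the boundary.
\end{itemize}
Horizontal composition glues the handlebodies along the capping discs and adds weights. The monoidal structure is disjoint union.

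To describe vertical composition, let $\lambda_\Sigma\subset H_1(\ol\Sigma;\mathbb R)$ be the Lagrangian of classes which vanish in $H_\Sigma$. Let $M^+\colon\ol\Sigma\to\ol{\Sigma'}$ be $M$ with solid cylinders glued to its vertical boundary. When $M\colon\Sigma\to\Sigma'$ is composed with $M'\colon\Sigma'\to\Sigma''$, the weights in each component are added, and then corrected by the Maslov index of
\[ (M^+)_*\lambda_\Sigma,\qquad \lambda_{\Sigma'},\qquad (M'^+)^*\lambda_{\Sigma''} \]
in that component, as in \cite{Lim,DGGPR}.

The bicategory $\B^{\mathrm{sig}}$ is defined in the same way with a single weight on each (possibly empty) $M$, and $\B^{\mathrm{or}}$ is defined with no weights.
\end{defn}

We use two properties of the Maslov index. It vanishes if two of the Lagrangians agree. For three distinct lines in a symplectic plane it is $\pm1$, and an anti-symplectic map reverses this sign.

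A diffeomorphism of surfaces relative to the boundary gives, with any weights, an invertible 2-morphism. We call this a \emph{mapping cylinder}.

\subsection{Some relations between bordisms}

Write $n$ for the object consisting of $n$ circles. The pants, cup, copants and cap, each filled with a ball, are denoted
\[ m\colon 2\to1,\qquad u\colon0\to1,\qquad \Delta\colon1\to2,\qquad \kappa\colon1\to0. \]
Let $\alpha,\lambda,\rho,\beta,\theta$ be the usual associator, unitors, braiding and Dehn twist, as mapping cylinders of weight $0$. The handedness of $\beta$ and $\theta$ is chosen so that, when extended over the ball, they insert a positive crossing and a positive twist in ribbons running to the incoming discs. Let $z$ be the identity bordism of the cylinder with weight $1$.

Let $F=m\Delta$ be the twice-holed torus. Let $a_1,a_2\subset F$ be the two circles along which $m$ and $\Delta$ are glued, and let $b\subset F$ be the curve around the hole, which meets each $a_j$ once. Let $c\subset\Delta m$ be the curve separating the two left boundary circles from the two right ones. We use the following handle attachments:
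\begin{itemize}
\item $\eta\colon\id_2\to\Delta m$, a 1-handle with belt circle $c$, and its reverse $\eta^\dag$;
\item $\epsilon\colon m\Delta\to\id_1$, a 2-handle along $b$, and its reverse $\epsilon^\dag$;
\item $\mu^\dag\colon\id_1\to u\kappa$, a 2-handle along the core of the cylinder;
\item $\nu^\dag\colon\kappa u\to\id_0$, a 3-handle.
\end{itemize}
All of these lie in $\B$. The next lemma collects standard relations from \cite{BDSV14,BDSV15} which do not involve a 0-handle.

\begin{lem}\label{lem:rel}
The handle attachments can be weighted so that the following hold.
\begin{enumerate}
\item $(m,u,\alpha,\lambda,\rho,\beta,\theta)$ is a balanced braided pseudomonoid. On each of the annuli $\kappa m$ and $\Delta u$, the twists $\theta$ at the two boundary circles are equal.
\item There are adjunctions $m\dashv\Delta$, $\Delta\dashv m$ and $\kappa\dashv u$, with units and counits $(\eta,\epsilon)$, $(\epsilon^\dag,\eta^\dag)$ and $(\mu^\dag,\nu^\dag)$ respectively.
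\item The isomorphisms between left adjoints induced by $\alpha,\lambda,\rho,\beta$ are mapping cylinders.
\item The mates of $\alpha^{\pm1}$ under $m\dashv\Delta$,
\[ \phi_1\colon(m\sqcup\id)(\id\sqcup\Delta)\to\Delta m,\qquad \phi_2\colon(\id\sqcup m)(\Delta\sqcup\id)\to\Delta m, \]
are mapping cylinders. The mates $\phi_1^\dag,\phi_2^\dag$ of $\alpha^{\mp1}$ under $\Delta\dashv m$ are their inverses, up to weight.
\end{enumerate}
\end{lem}
\begin{proof}
The relations in (1) are isotopies of planar surfaces, for which there are no Maslov corrections.

Now ignore weights. In the full oriented bordism bicategory, the reverse of any surface $W$ is both left and right adjoint to $W$, and all four units and counits have underlying manifold $W\times[0,1]$. These adjunctions are compatible with composition and with diffeomorphisms of $W$. Taking $W=m$ and $W=u$ gives (2), and the compatibility gives (3).

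Each $\phi_j$ consists of the 1-handle $\eta$ and the 2-handle $\epsilon$. In the four-holed sphere on which $\alpha$ acts, the belt circle of the first meets the attaching circle of the second once, so the handles cancel. Reversing the bordism $\phi_j$ gives $\phi_j^\dag$, and the reverse of a mapping cylinder is its inverse. This proves (4).

Finally, choose the weights in each adjunction so that one triangle identity holds exactly. The other triangle composite is then idempotent and invertible, hence the identity.
\end{proof}

\subsection{The target bicategory}

The bicategory $\Pres$ consists of locally presentable $k$-linear categories, cocontinuous linear functors and natural transformations. Its tensor product $\boxtimes$ is universal for functors which are linear and cocontinuous in each variable, and its unit is $\Vect$. We write $\Fun$ for its hom categories. Taking linear presheaves identifies the bicategory $\Bimod$ of small linear categories and bimodules with a full symmetric monoidal subbicategory of $\Pres$.

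The following is due to Stefanich \cite{Ste}; see also Kanda \cite{Kan}. We include a proof.

\begin{lem}\label{lem:groth}
A dualisable object $\A$ of $\Pres$ is a Grothendieck abelian category in which products are exact.
\end{lem}
\begin{proof}
Let $\mathcal M$ be the category of linear presheaves on a small dense subcategory of $\A$. Let $R\colon\A\to\mathcal M$ be the restricted Yoneda embedding and $L$ its left adjoint. Since $\A^\vee\boxtimes\mathcal M$ is the category of continuous functors $(\A^\vee)^{\mathrm{op}}\to\mathcal M$, and similarly for $\A$, the functor $\id\boxtimes L$ has a fully faithful right adjoint, namely composition with $R$. Hence $\Fun(\A,\mathcal M)\to\Fun(\A,\A)$ is essentially surjective. So there is a cocontinuous $s\colon\A\to\mathcal M$ with $Ls\cong\id$.

The adjoint map $s\to R$ defines a transformation $\tau\colon sL\to\id$ on representable presheaves, and so on all of $\mathcal M$ by cocontinuity. The map $L\tau$ is the given isomorphism $LsL\cong L$, as this holds on representables. Therefore
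\[ \Hom(X,LN)\xrightarrow{\ f\mapsto\tau_N\circ s(f)\ }\Hom(sX,N)\xrightarrow{\ L\ }\Hom(X,LN) \]
is the identity. Thus $\Hom(X,L-)$ is a retract of a representable functor, and $L$ preserves all limits.

In particular $\A$ is an exact localisation of $\mathcal M$, so it is a Grothendieck category. A product of epimorphisms $f_j$ in $\A$ is isomorphic to $L(\prod_j sf_j)$, which is an epimorphism.
\end{proof}

\section{The extended Kerler--Lyubashenko TQFT}\label{s:kl}

\subsection{Modular tensor categories and their TQFTs}

\begin{defn}
A \emph{modular tensor category} is a finite ribbon tensor category $\C$ in which every transparent object is a direct sum of copies of $\one$. Here an object is \emph{transparent} if its double braiding with every object is the identity.
\end{defn}

By Shimizu \cite{Shi}, this agrees with the notion used in \cite{KL,DGGPR}. We need three standard facts about such a category.
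\begin{itemize}
\item The coend $\mathcal L=\int^{X\in\C}X^*\otimes X$ can be computed over the subcategory $\Proj(\C)$ of projective objects, and so is a finite colimit \cite[\S5.1]{KL}.
\item The modified trace gives natural isomorphisms $\C(X,Q)^*\cong\C(Q,X)$ for $Q$ projective \cite{DGGPR}.
\item The $\pm1$-framed unknots, evaluated with a non-zero integral of $\mathcal L$, give non-zero scalars $p_\pm$ \cite{DGGPR}.
\end{itemize}
The \emph{anomaly} of $\C$ is $p_+/p_-$. It does not depend on the choice of integral.

A \emph{marked surface} is a closed oriented surface with a Lagrangian in its first homology and finitely many framed, signed points labelled by objects of $\C$. A weighted bordism between marked surfaces, containing a $\C$-labelled ribbon graph, is \emph{admissible} if each component meets the source or contains an edge with projective label.

\begin{thm}[{\cite[\S4]{DGGPR}}]\label{thm:dggpr}
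Let $\delta$ be a square root of the anomaly of $\C$. There is a symmetric monoidal functor $V$ from marked surfaces and admissible bordisms to $\Vect$ with the following properties.
\begin{enumerate}
\item Raising the weight by $1$ multiplies $V$ by $\delta$.
\item $V$ is linear in each coupon. It is unchanged when the part of a graph inside a ball is replaced by one with the same evaluation in $\C$, provided that admissibility is witnessed outside the ball.
\item If $\Sigma$ is connected, then $V(\Sigma)$ is spanned by the admissible ribbon graphs in any handlebody bounded by $\Sigma$.
\item Let $\Sigma$ be connected of genus $g$, and let $X$ be the tensor product of its labels, with those at negative points dualised. Then $V(\Sigma)\cong\C(\mathcal L^{\otimes g}\otimes X,\one)^*$, naturally in the labels.
\end{enumerate}
\end{thm}

In \cite{DGGPR} one chooses a square root of $p_+p_-$, which is $\delta p_-$ in our notation. The graphs there may also have red components. These can be traded for ordinary ones in the presence of a projective edge, which gives (3) as stated.

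\begin{lem}\label{lem:sphere}
Let $\Sigma$ be a marked sphere with at least one projective label, and let $X$ be as in (4). Placing a coupon in a ball gives an isomorphism $\C(\one,X)\to V(\Sigma)$.
\end{lem}
\begin{proof}
The map is surjective by (2) and (3). As $X$ is projective, (4) and the modified trace show that the dimensions agree.
\end{proof}

Let $\Sigma(Q,Q')$ be a marked surface with two distinguished points $(Q,+)$ and $(Q',-)$. Let $\Sigma^\sharp$ be obtained by deleting discs around these points and gluing the two resulting circles. Attaching a 1-handle with a $Q$-labelled ribbon along its core gives a \emph{gluing bordism} $\Sigma(Q,Q)\to\Sigma^\sharp$. Sliding coupons along this ribbon shows that the induced maps are dinatural in $Q$.

\begin{lem}[cf.\ \cite{HR}]\label{lem:glue}
The gluing bordisms induce an isomorphism
\[ \int^{Q\in\Proj(\C)}V(\Sigma(Q,Q))\longrightarrow V(\Sigma^\sharp). \]
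\end{lem}
\begin{proof}
We may assume that $\Sigma^\sharp$ is connected. Fill it with a handlebody in which the gluing circle bounds a disc. Any admissible graph in this handlebody can be isotoped so that a projective edge crosses the disc. The edges crossing the disc can then be fused into a single projective edge. Cutting along the disc exhibits the resulting vector in the image of a gluing bordism. So the map is surjective, and it remains to compare dimensions.

Put $K=\C(-,\one)^*$, a right exact functor. Suppose first that the two points lie on the same component. By (4), the source has the form
\[ \int^QK(Y\otimes Q^*\otimes Q)\cong K(Y\otimes\mathcal L). \]
If they lie on different components, it has the form
\[ \int^QK(Y\otimes Q)\otimes K(Q^*\otimes Y')\cong\int^QK(Y\otimes Q)\otimes\C(Q,Y')\cong K(Y\otimes Y'). \]
The last isomorphism holds because both sides are right exact in $Y'$ and agree on projectives. In both cases (4) identifies the result with $V(\Sigma^\sharp)$.
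\end{proof}

\subsection{Defining $\KL$}

Fix a family $(\C_i,\delta_i)_{i\in I}$, with functors $V_i$ as in Theorem \ref{thm:dggpr}. We first form their direct sum $V$. Allow labels from all the $\C_i$, and let Lagrangians and weights be given componentwise. A \emph{colouring} of a surface or bordism assigns to each component an index $i$ such that all labels in that component belong to $\C_i$. Define $V$ as the sum, over all colourings, of the tensor product of the values of the appropriate $V_i$ on the components.

By admissibility, a colouring of the source of a bordism has at most one extension to the bordism. So $V$ is well-defined even when $I$ is infinite. It is a symmetric monoidal functor, because a colouring of a composite is a compatible pair of colourings.

Let $\cP$ be the disjoint union of the categories $\Proj(\C_i)$, with only zero morphisms between different ones. We now fill in the corners, as in \cite{Lim}.

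\begin{constr}\label{constr:kl}
Define $\KL\colon\B\to\Bimod$ as follows.
\begin{itemize}
\item A finite set $S$ is sent to $\cP^{\otimes S}$.
\item Let $\Sigma\colon S\to S'$, and let $P\in\cP^{\otimes S}$ and $Q\in\cP^{\otimes S'}$. Let $\ol\Sigma(P,Q)$ be $(\ol\Sigma,\lambda_\Sigma)$ with the centres of the incoming discs marked $(P_s,+)$ and those of the outgoing discs marked $(Q_s,-)$. Then $\Sigma$ is sent to the bimodule $(Q,P)\mapsto V(\ol\Sigma(P,Q))$. Morphisms of $\cP$ act by cylinders containing coupons.
\item A 2-morphism $M$ is sent to the maps $V(M^+)$, where $M^+$ has the weights of $M$ and carries labelled ribbons along the axes of the solid cylinders.
\end{itemize}
The unit constraint is given by Lemma \ref{lem:sphere}. The composition constraint
\[ \int^{Q}V(\ol\Sigma(P,Q))\otimes V(\ol{\Sigma'}(Q,R))\longrightarrow V(\ol{\Sigma'\Sigma}(P,R)) \]
is induced by the gluing bordism $G$ of weight $0$ with one 1-handle for each common circle.
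\end{constr}

\subsection{Functoriality of $\KL$}

\begin{thm}\label{thm:kl}
$\KL$ is a representation of $\B$. Its value on the circle is $\prod_i\Ind(\C_i)$ as a balanced braided monoidal category, and $z$ acts on the $i$th factor by $\delta_i$.
\end{thm}
\begin{proof}
Both $\B$ and $\Bimod$ underlie symmetric monoidal double categories with companions. The additional arrows are bijections of finite sets in the first case and linear functors in the second. By \cite{HS}, a strong symmetric monoidal double functor between such double categories induces a symmetric monoidal functor of bicategories. Bijections act on our construction by relabelling, so it suffices to check the axioms of such a double functor.

Vertical composition and disjoint unions are respected because $V$ is a symmetric monoidal functor. The unit constraint is invertible by Lemma \ref{lem:sphere}. The composition constraint is invertible by Lemma \ref{lem:glue}, applied to one circle and one colour at a time.

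Each remaining axiom equates the values of $V$ on two bordisms. The weights always agree. Indeed, $\lambda_{\Sigma'\Sigma}$ is spanned by lifts of $\lambda_\Sigma\oplus\lambda_{\Sigma'}$ and by the gluing circles, so
\[ G_*(\lambda_\Sigma\oplus\lambda_{\Sigma'})=\lambda_{\Sigma'\Sigma},\qquad G^*\lambda_{\Sigma'\Sigma}=\lambda_\Sigma\oplus\lambda_{\Sigma'}. \]
Hence composing with $G$ on either side produces no Maslov correction. The bordisms themselves agree as follows.
\begin{itemize}
\item \emph{Naturality.} Let $M'\star M$ be a horizontal composite. Both $G\circ(M^+\sqcup M'^+)$ and $(M'\star M)^+\circ G$ are obtained from $(M'\star M)^+$ by attaching a 2-handle along each gluing circle of its source, with a ribbon along the co-core. For the first bordism, this 2-handle is the union of two solid cylinders and a neighbourhood of the core of the 1-handle joining them.
\item \emph{Associativity and monoidality.} The two sides attach the same 1-handles, in different orders.
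\item \emph{Unitality.} Attaching a ball containing a coupon by a 1-handle gives a cylinder containing that coupon.
\end{itemize}

The category of presheaves on $\cP$ is $\prod_i\Ind(\C_i)$, by the restricted Yoneda embedding. By Lemma \ref{lem:sphere}, a connected planar surface with $n$ inputs and one output gives the bimodule $\C_i(Q,P_1\otimes\dots\otimes P_n)$ on the $i$th factor, and the composition constraints are composition in $\C_i$. A mapping cylinder acts by transporting the graph in the ball. So $\alpha,\lambda,\rho,\beta,\theta$ give the corresponding structure maps of $\C_i$. The claim about $z$ is Theorem \ref{thm:dggpr}(1).
\end{proof}

\section{The category assigned to the circle}\label{s:circle}

Let $Z$ be any representation of $\B$, and put $\A=Z(1)$. In this section a bordism and its image under $Z$ have the same name. By Lemma \ref{lem:rel}(1), $\A$ is a balanced braided monoidal category, with $X\otimes Y=m(X\boxtimes Y)$ and $\one=u(k)$.

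The annuli $\kappa m$ and $\Delta u$ make $\A$ self-dual in $\Pres$. Put
\[ \langle X,Y\rangle=\kappa(X\otimes Y),\qquad D=\Delta(\one)\in\A\boxtimes\A. \]
Self-duality gives equivalences
\begin{equation}\label{eq:dual}
\begin{aligned}
\A&\simeq\Fun(\A,\Vect), & Y&\mapsto\langle Y,-\rangle,\\
\A\boxtimes\A&\simeq\Fun(\A,\A), & G\boxtimes W&\mapsto\langle W,-\rangle\cdot G.
\end{aligned}
\end{equation}
The second sends $\Delta(X)$ to $X\otimes-$, since the corresponding surfaces are diffeomorphic. In particular it sends $D$ to the identity. By Lemma \ref{lem:groth}, both $\A$ and $\A\boxtimes\A$ are Grothendieck categories with exact products.

\subsection{Rigidity}

For $N\in\A$ and a set $J$, consider the canonical map
\begin{equation}\label{eq:small}
k^J\cdot N\longrightarrow N^J.
\end{equation}
Its restriction to $V\cdot N$ is a split monomorphism for each finite-dimensional $V\subset k^J$. Filtered colimits are exact, so \eqref{eq:small} is always a monomorphism.

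\begin{defn}
An object $N\in\A$ is \emph{small} if \eqref{eq:small} is an isomorphism for every set $J$.
\end{defn}

In $\Vect$, the small objects are the finite-dimensional ones.

\begin{lem}\label{lem:small}
Small objects are closed under finite sums, subobjects and quotients. An object is small if and only if it is dualisable.
\end{lem}
\begin{proof}
Both sides of \eqref{eq:small} are exact functors of $N$, and the map is always a monomorphism. By the snake lemma its cokernel is an exact functor of $N$. This gives the first claim.

The functor $u$ is a right adjoint, so it preserves products, and $\one$ is small. If $N$ is dualisable, then $N\otimes-$ preserves sums and products, so $N$ is small.

Conversely, let $N$ be small, and let $\iota\colon\Vect\to\A$ be the exact functor $V\mapsto V\cdot N$. It preserves products of spaces of the form $k^J$. Every vector space is a retract of such a space, so $\iota$ preserves all products. By the adjoint functor theorem it has a left adjoint $\ell$, and $\ell\dashv\iota$ is an adjunction in $\Pres$. Hence the functor $-\otimes N=m(\id\boxtimes\iota)$ has the left adjoint
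\[ E=(\id\boxtimes\ell)\Delta. \]

The associator makes $-\otimes N$ a functor of left $\A$-modules. Its mate $E(X\otimes Y)\to X\otimes E(Y)$ is the composite of the mates for $\Delta$ and for $\id\boxtimes\ell$. The first is $\phi_1^\dag$, which is invertible by Lemma \ref{lem:rel}(4). The second is invertible because $X\otimes-$ and $\ell$ act on different factors of $\A\boxtimes\A$. So the adjunction is one of left $\A$-module functors. These are the functors given by right multiplication by objects, so $E(\one)$ is a dual of $N$. As $\A$ is braided, it is a dual on both sides.
\end{proof}

The last step is the usual passage from adjoints of the tensor product to duals; compare \cite{BJS}. The next proposition shows that there are enough objects to which it applies.

\begin{prop}\label{prop:enough}
Every object of $\A$ is the directed union of its dualisable subobjects. In particular, $\otimes$ is exact in each variable.
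\end{prop}
\begin{proof}
Fix $Y\in\A$. By \eqref{eq:dual}, a morphism $t\colon G\boxtimes W\to V\cdot D$ is a family of maps $\langle W,X\rangle\cdot G\to V\cdot X$, natural in $X$. Applying $\langle Y,-\rangle$ gives
\begin{equation}\label{eq:tx}
\langle W,X\rangle\otimes\langle Y,G\rangle\longrightarrow\langle V\cdot Y,X\rangle.
\end{equation}
So each $x\in\langle Y,G\rangle$ determines a morphism $t[x]\colon W\to V\cdot Y$. This construction is natural in $W$ and $V$.

Objects of the form $G\boxtimes W$ generate $\A\boxtimes\A$, so the morphisms $t\colon G\boxtimes W\to D$ are jointly epimorphic. Cocontinuous functors preserve this property. Hence the corresponding maps \eqref{eq:tx} are jointly surjective onto $\langle Y,X\rangle$, for each $X$. The quotient of $Y$ by the images of all the $t[x]$ therefore pairs to zero with every $X$, and so it vanishes. By Lemma \ref{lem:small}, it now suffices to show that the image $N$ of each $f=t[x]\colon W\to Y$ is small.

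Let $J$ be a set, with projections $\pi_j\colon W^J\to W$. The functor $\Delta u$ is a composite of right adjoints, so $D^J=k^J\cdot D$. The maps $t\circ(G\boxtimes\pi_j)$ therefore assemble into a morphism
\[ t'\colon G\boxtimes W^J\longrightarrow k^J\cdot D. \]
By naturality, the composite of $t'[x]\colon W^J\to k^J\cdot Y$ with $k^J\cdot Y\to Y^J$ is $f^J$. As $k^J\cdot(Y/N)\to(Y/N)^J$ is a monomorphism, $t'[x]$ lands in $k^J\cdot N$. So $f^J\colon W^J\to N^J$ factors through \eqref{eq:small}. But $f^J$ is an epimorphism, because products are exact. Thus \eqref{eq:small} is an isomorphism, and $N$ is small.

The last claim follows since tensoring with a dualisable object is exact.
\end{proof}

\subsection{Finiteness}

\begin{lem}\label{lem:unit}
The unit is a direct sum $\bigoplus_{i\in I}\one_i$ of simple objects, and $\A=\prod_i\A_i$ as a balanced braided monoidal category, where $\A_i=\one_i\otimes\A$.
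\end{lem}
\begin{proof}
We first show that every subobject $U\subset\one$ is a summand, following \cite[Proposition 1.17]{DM}. Since $\otimes$ is exact, any two subobjects of $\one$ satisfy
\[ U\cap U'\cong U\otimes U',\qquad \one/(U+U')\cong(\one/U)\otimes(\one/U'). \]
Put $Q=\one/U$. The map $U\otimes Q\to Q$ is both zero and a monomorphism, so $U\otimes Q=0$. By Lemma \ref{lem:small}, $U$ and $Q$ are dualisable, and there is an exact sequence $0\to Q^*\to\one\to U^*\to0$. Any dual $X^*$ is a retract of $X^*\otimes X\otimes X^*$, so $U\otimes Q^*=0=Q\otimes U^*$. Taking $U'=Q^*$ above gives $\one=U\oplus Q^*$. Write $e_U$ for the corresponding idempotent in the commutative ring $\Hom(\one,\one)$.

Suppose that $\one$ is not the sum of its simple subobjects. Then it has a non-zero summand $U$ with no simple subobject. Since $\kappa(U)^*=\Hom(U,\one)\ne0$, we can choose $0\ne v\in\kappa(U)$. The subobjects $U'\subset U$ with $e_{U'}v=0$ form a directed family; let $K$ be their union. As $\kappa$ is cocontinuous, $e_Kv$ lies in some $\kappa(U')$, so $e_Kv=e_{U'}e_Kv=0$.

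The complement of $K$ in $U$ is therefore non-zero. It has no simple subobject, so it is a direct sum of infinitely many non-zero subobjects $U_n$. Since $\kappa$ preserves sums, $e_{U_n}v=0$ for some $n$. Then $U_n\subset K$, a contradiction.

So $\one=\bigoplus_i\one_i$ with each $\one_i$ simple. As $\one_i\otimes\one_j=0$ for $i\ne j$, the decomposition of $\A$ follows.
\end{proof}

\begin{prop}\label{prop:finite}
The category $\C_i$ of dualisable objects of $\A_i$ is a finite ribbon tensor category, and $\A_i\simeq\Ind(\C_i)$.
\end{prop}
\begin{proof}
Let $X\in\C_i$ be a directed union of subobjects $X_a$. As $\one_i$ is simple, the coevaluation $\one_i\to X\otimes X^*$ lands in some $X_a\otimes X^*$, and then $X_a=X$. All subobjects of $X$ lie in $\C_i$, so $X$ is noetherian. By duality it is also artinian, so it has finite length.

Hence $\Hom(X,-)$ preserves direct sums. Applying it to \eqref{eq:small} shows that $\Hom(X,N)$ is finite-dimensional for all $N\in\C_i$. So $\C_i$ is a tensor category. By Proposition \ref{prop:enough}, it generates $\A_i$ and contains all objects of finite length. Thus $\A_i\simeq\Ind(\C_i)$.

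In particular $\one_i$ is compact. The functor $\Delta$ has the cocontinuous right adjoint $m$, so $\Delta(\one_i)$ is compact too. It is therefore a quotient of a finite sum $\bigoplus_aG_a\boxtimes W_a$, in which the $G_a$ may be taken dualisable. Under \eqref{eq:dual}, $\Delta(\one_i)$ is the projection onto $\A_i$. So every object of $\A_i$ is a quotient of a sum of copies of
\[ G=\one_i\otimes\bigoplus_aG_a\in\C_i. \]
By Takeuchi's theorem \cite[Theorem 1.9.15]{EGNO}, $\C_i$ is the category of finite-dimensional comodules over a coalgebra. We have just shown that this coalgebra is spanned by the matrix coefficients of $G$. It is thus finite-dimensional, and $\C_i$ is finite.

Finally, Lemma \ref{lem:rel}(1) gives $\kappa(\theta_X\otimes\id_Y)=\kappa(\id_X\otimes\theta_Y)$. Since $\kappa\dashv u$, every $e\colon X\otimes Y\to\one$ satisfies $e\circ(\theta_X\otimes\id)=e\circ(\id\otimes\theta_Y)$. Taking $e$ to be an evaluation map gives $\theta_{Y^*}=(\theta_Y)^*$.
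\end{proof}

A weight may be moved freely within a component of a bordism. Applied to the cylinder $m(u\sqcup\id)$, this gives $z_X=z_\one\otimes\id_X$. So $z$ acts on each $\A_i$ by a scalar $\delta_i\in k^\times$.

The functor $m$ vanishes on $\A_i\boxtimes\A_j$ for $i\ne j$. By adjunction, $\Delta$ maps $\A_i$ into $\A_i\boxtimes\A_i$. Hence both adjunctions between $m$ and $\Delta$ restrict to each factor.

\subsection{Modularity}

\begin{prop}\label{prop:modular}
Every transparent object $X\in\C_i$ is a direct sum of copies of $\one_i$.
\end{prop}
\begin{proof}
Let $t_1,t_2$ be the Dehn twists of $F=m\Delta$ about $a_1,a_2$. They act on $F(X)=m(\Delta X)$ through $\theta\boxtimes\id$ and $\id\boxtimes\theta$. By Lemma \ref{lem:rel}(4), $\Delta X$ is obtained from $D$ by applying $X\otimes-$ to the first factor, naturally in $X$. On $D$ we have $\theta\boxtimes\id=\id\boxtimes\theta$. Since $X$ is transparent, $\theta_{X\otimes Y}=\theta_X\otimes\theta_Y$ for all $Y\in\A$. It follows that
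\[ (t_1t_2^{-1})_X=F(\theta_X). \]
Every mapping class of $F$ commutes with $F(\theta_X)$, by naturality. So every conjugate of $(t_1t_2^{-1})^{\pm1}$ acts on $F(X)$ as $F(\theta_X)^{\pm1}$, up to a non-zero scalar coming from weights.

One such conjugate $p$ takes $a_1$ to $a_2$. To see this, draw $F$ as $\mathbb R^2/\mathbb Z^2$ with holes at $(0,0)$ and $(\frac12,\frac12)$, and with $a_1,a_2$ the horizontal circles at heights $\frac14,\frac34$. A quarter turn preserves both holes and takes $a_1,a_2$ to the vertical circles at $\frac14,\frac34$. Adjust it near the holes to fix the boundary. It then conjugates $t_1t_2^{-1}$, or its inverse, to the map $p$ which pushes the second hole once upwards around the torus. This push drags $a_1$ to a curve passing just above that hole, which is isotopic to $a_2$.

Now consider
\[ q_1=(\mu^\dag\boxtimes\id)_{\Delta X}\colon\Delta X\to\one_i\boxtimes X,\qquad q_2=(\id\boxtimes\mu^\dag)_{\Delta X}\colon\Delta X\to X\boxtimes\one_i. \]
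Here we have used $(\kappa\boxtimes\id)\Delta\cong\id\cong(\id\boxtimes\kappa)\Delta$, and that $\Delta X$ lies in $\A_i\boxtimes\A_i$. The map $m(q_j)$ is the value at $X$ of the 2-handle along $a_j$. As $p(a_1)=a_2$, the maps $m(q_2)\circ p_X$ and $m(q_1)$ differ by an isomorphism of their targets. The kernel of $m(q_2)$ is preserved by $F(\theta_X)^{\pm1}$, by naturality, and hence by $p_X^{\pm1}$. So $m(q_1)$ and $m(q_2)$ have the same kernel. Moreover both are split epimorphisms: $a_j$ meets $b$ once, so the 2-handle along $a_j$ cancels the 1-handle $\epsilon^\dag$.

The functor $m$ is exact, as it has adjoints on both sides. It is faithful on $\A_i\boxtimes\A_i$, because every non-zero object there contains a simple object $S\boxtimes S'$, and $S\otimes S'\ne0$. Therefore $q_1$ and $q_2$ are epimorphisms with the same kernel, and
\[ \one_i\boxtimes X\cong X\boxtimes\one_i. \]
Since $\kappa(\one_i)^*=\Hom(\one_i,\one)=k$, applying $\kappa\boxtimes\id$ gives $X\cong\kappa(X)\cdot\one_i$.
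\end{proof}

Lemma \ref{lem:unit} and Propositions \ref{prop:finite} and \ref{prop:modular} together prove:

\begin{thm}\label{thm:circle}
For every representation $Z$ of $\B$ there is a family of modular tensor categories $\C_i$ with $Z(S^1)\simeq\prod_i\Ind(\C_i)$ as balanced braided monoidal categories. The 2-morphism $z$ acts on the $i$th factor by a scalar $\delta_i\in k^\times$.
\end{thm}

\section{The classification of representations}\label{s:classify}

\subsection{Generators for the non-compact bordism bicategory}

A \emph{word} is a 1-morphism in the free symmetric monoidal bicategory on one object and the 1-morphisms $m,u,\Delta,\kappa$. Every surface is diffeomorphic to the realisation of a word. We may therefore replace $\B$ by the equivalent bicategory whose objects and 1-morphisms are the free ones, and whose 2-morphisms are those of $\B$ between their realisations.

The following is the non-compact counterpart of the fullness result in \cite[\S5.2]{Lim}.

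\begin{prop}\label{prop:gen}
Let $\G$ be a class of 2-morphisms of $\B$ which contains the identities and coherence isomorphisms, and is closed under both compositions, disjoint unions and inverses. If $\G$ contains
\[ \alpha,\ \lambda,\ \rho,\ \beta,\ \theta,\ z,\ \eta,\ \epsilon,\ \eta^\dag,\ \epsilon^\dag,\ \mu^\dag,\ \nu^\dag, \]
then it contains every 2-morphism.
\end{prop}
\begin{proof}
Each component of a 2-morphism meets its source, so its weight can be changed by inserting $z^{\pm1}$. We may thus ignore weights.

\emph{Step 1: changing the word.} The 2-dimensional bordism category is the free symmetric monoidal category on a commutative Frobenius algebra \cite{Koc}. By Lemma \ref{lem:rel}, each axiom of such an algebra is realised by a mapping cylinder in $\G$. So any two words whose surfaces are diffeomorphic relative to the boundary are joined by some mapping cylinder in $\G$. To show that $\G$ contains all mapping cylinders, it now suffices to treat the self-diffeomorphisms of one word of each diffeomorphism type. Permutations of closed components are coherence isomorphisms, so we may assume the surface is connected.

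\emph{Step 2: planar surfaces.} Attaching one of the annuli $\kappa m$, $\Delta u$ to a boundary circle turns it from an output into an input, or conversely. Attaching both returns the original word, up to a mapping cylinder in $\G$ supported on the two annuli. By the interchange law, a 2-morphism lies in $\G$ provided that it does after one circle is turned around.

The sphere has trivial mapping class group, so we may assume that there is exactly one output. The mapping class group is then a framed pure braid group. On an iterated product of pants, each of its elements is a composite of $\alpha^{\pm1}$, $\beta^{\pm1}$ and $\theta^{\pm1}$.

\emph{Step 3: the one-holed torus.} Let $T=Fu$, with curves $a=a_1$ and $b$. The twist about $a$ lies in $\G$. As in \cite{BDSV15}, consider the composite
\[ g\colon Fu\xrightarrow{\ \epsilon^\dag Fu\ }FFu\xrightarrow{\ t_c\ }FFu\xrightarrow{\ F\epsilon u\ }Fu, \]
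where $t_c$ is the twist about the curve $c$ in the middle factor $\Delta m$. By Step 2, $g$ lies in $\G$.

Write $a,b$ for the curves in the original copy of $F$, and $a',b'$ for those in the new one. The curve $c$ meets each of $b,b'$ once. So the attaching circle $t_c^{-1}(b)$ of the 2-handle meets the belt circle $b'$ of the 1-handle once, and $g$ is a mapping cylinder.

The curves $a,a',c$ bound a pair of pants, so we can orient them to have $c=a+a'$ in homology. Then $t_c(a)=a$ and $t_c(b')=b'+sc$, for a sign $s$. In the first bordism $b'$ is null-homologous, so $a$ is homologous there to $a-sb'$. Since
\[ t_c(a-sb')=-a'-sb', \]
we find that $g(a)=\pm a\pm b$ in homology. Thus $g(a)$ meets $a$ once, after an isotopy. The twists $t_a$ and $gt_ag^{-1}$ about these two curves generate the mapping class group of $T$.

\emph{Step 4: all surfaces.} Write a connected surface of genus $h$ as $W(T^{\sqcup h}\sqcup\id)$, with $W$ planar. Its mapping class group is generated by the mapping classes of the copies of $T$ and by twists about curves disjoint from all the copies of $a$. This follows from Lickorish's theorem and the Birman exact sequence \cite[\S4.4]{FM}. Generators of the first kind lie in $\G$ by Step 3. Those of the second kind are supported in the planar word $W(m^{\sqcup h}\sqcup\id)$, and lie in $\G$ by Step 2. So $\G$ contains all mapping cylinders.

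\emph{Step 5: handles.} Every component of a 2-morphism meets its source. It therefore has a handle decomposition, relative to the source, with no 0-handles \cite[\S8]{Mil}. Up to mapping cylinders, each remaining handle has a standard form.
\begin{itemize}
\item For a 1-handle, write the source as $W(u\sqcup u\sqcup\id)$, with the two feet in the two cups. The handle is $\eta$, applied just after the cups.
\item For a 2-handle, write the source as $W(\Delta u\sqcup\id)$, with $\Delta u$ a neighbourhood of the attaching circle. The handle is $\mu^\dag$, applied to one boundary circle of this annulus.
\item A 3-handle is $\nu^\dag\sqcup\id$.
\end{itemize}
All of these lie in $\G$.
\end{proof}

\subsection{Comparing two representations}

We regard $\B$ as presented by one object, the four generating 1-morphisms, all its 2-morphisms, and all the relations which hold between them. Schommer-Pries' cofibrancy theorem \cite[Theorem 2.78]{SP} then describes its 2-groupoid of representations, up to equivalence, as follows.
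\begin{itemize}
\item Representations may be taken to be strict.
\item An equivalence $Z\to Z'$ is given by an equivalence $\Phi\colon Z(1)\to Z'(1)$ and invertible 2-morphisms
\[ \varphi_w\colon Z'(w)\,\Phi^{\boxtimes S}\longrightarrow\Phi^{\boxtimes S'}Z(w) \]
for the generators $w\colon S\to S'$ among $m,u,\Delta,\kappa$. These determine $\varphi_w$ for all words $w$, and the only condition is that $\varphi$ be natural with respect to all 2-morphisms.
\item An isomorphism between two equivalences is a natural isomorphism between the functors $\Phi$ which intertwines the four maps $\varphi_w$.
\end{itemize}

Naturality for $\alpha,\lambda,\rho,\beta,\theta$ says exactly that $(\Phi,\varphi_m,\varphi_u)$ is a balanced braided monoidal equivalence. Given such an equivalence, uniqueness of left adjoints provides unique $\varphi_\Delta$ and $\varphi_\kappa$ for which naturality also holds for $\epsilon^\dag,\eta^\dag,\mu^\dag,\nu^\dag$.

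\begin{prop}\label{prop:compare}
Let $Z,Z'$ be representations of $\B$, and let $\Phi\colon Z(1)\to Z'(1)$ be a balanced braided monoidal equivalence. Use $\Phi$ to match the factors in Theorem \ref{thm:circle}, and let $\delta_i,\delta_i'$ be the scalars by which $z$ acts.
\begin{enumerate}
\item We have $\delta_i^2=\delta_i'^2$ for all $i$.
\item If $\delta_i=\delta_i'$ for all $i$, then $\Phi$ extends uniquely to an equivalence $Z\to Z'$ of the above form.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\varphi_\Delta,\varphi_\kappa$ as just described; this choice is forced. For a 2-morphism $f\colon w\to w'$, transport $Z'(f)$ along $\Phi$ and $\varphi$ to a transformation $f'\colon Z(w)\to Z(w')$. Write $f$ for $Z(f)$ as before. The assignment $f\mapsto f'$ respects compositions, disjoint unions and coherence isomorphisms, and naturality for $f$ means that $f'=f$. This equality holds for
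\[ \alpha,\ \lambda,\ \rho,\ \beta,\ \theta,\ \epsilon^\dag,\ \eta^\dag,\ \mu^\dag,\ \nu^\dag, \]
and hence for $\phi_1^\dag$ and $\phi_2^\dag$. We now work in a single factor $\A_i$, and put $d=\delta_i'/\delta_i$, so that $z'=dz$.

Both $(\eta,\epsilon)$ and $(\eta',\epsilon')$ are adjunctions $m\dashv\Delta$. So there is an automorphism $\psi$ of $m$ with
\[ \epsilon'=\epsilon\circ(\psi\Delta),\qquad \eta'=(\Delta\psi^{-1})\circ\eta. \]
It follows that $\phi_1'$ is the mate, under $(\eta,\epsilon)$, of the transformation
\[ (\id_X\otimes\psi_{Y,Y'})\circ\alpha_{X,Y,Y'}\circ\psi_{X\otimes Y,Y'}^{-1}. \]
On the other hand, by Lemma \ref{lem:rel}(4), both $\phi_1$ and $\phi_1'$ are scalar multiples of $(\phi_1^\dag)^{-1}$. Taking mates is a linear bijection, so there is a scalar $s_1$ with
\[ \psi_{X\otimes Y,Y'}=s_1\,\id_X\otimes\psi_{Y,Y'}. \]
In the same way, $\phi_2$ gives $\psi_{X,Y\otimes Y'}=s_2\,\psi_{X,Y}\otimes\id_{Y'}$. Putting $Y=\one_i$ in both, we obtain
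\[ \psi_{X,Y'}=s_1s_2\,\id_X\otimes\psi_{\one_i,\one_i}\otimes\id_{Y'}. \]
So $\psi$ is a scalar $r$, and $\epsilon'=r\epsilon$, $\eta'=r^{-1}\eta$.

To determine $r$, consider, as in \cite{BDSV15}, the two endomorphisms of the cylinder
\[ x_\pm=\epsilon\circ\big(m(\theta^{\pm1}\sqcup\id)\Delta\big)\circ\epsilon^\dag. \]
Each consists of a 1-handle and a 2-handle whose circles meet once. It is therefore a mapping cylinder, and $x_\pm=z^{n_\pm}\theta^{j_\pm}$ in $\B$ for some integers $n_\pm,j_\pm$.

The middle twist preserves $\lambda_F=\langle a_1\rangle$, so composing it with $\epsilon^\dag$ gives no Maslov correction. Composing the result with $\epsilon$ gives the Maslov index of the three lines
\[ \langle b\pm a_1\rangle,\quad\langle a_1\rangle,\quad\langle b\rangle\quad\subset H_1(\ol F;\mathbb R). \]
These lines are distinct, and the two triples are exchanged by the anti-symplectic map $a_1\mapsto-a_1$, $b\mapsto b$. Hence $n_+-n_-=\pm2$.

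The definition of $x_\pm$ gives $x_\pm'=rx_\pm$, while the formula $x_\pm=z^{n_\pm}\theta^{j_\pm}$ gives $x_\pm'=d^{n_\pm}x_\pm$. Therefore
\[ r=d^{n_+}=d^{n_-}, \]
and $d^2=1$. This proves (1).

If $d=1$ in every factor, then $r=1$, so $f'=f$ holds for $z$, $\eta$ and $\epsilon$ as well. By Proposition \ref{prop:gen} it holds for all $f$. This proves (2).
\end{proof}

\subsection{The classification of non-compact 3D field theories}\label{ss:classify}

\begin{proof}[Proof of Theorem \ref{thmA:classify}]
(1) Let $Z$ be a representation of $\B$, and let $(\C_i,\delta_i)$ be given by Theorem \ref{thm:circle}. Choose any square roots $\delta_i'$ of the anomalies of the $\C_i$, and let $Z'$ be the theory $\KL$ of the family $(\C_i,\delta_i')$. By Theorem \ref{thm:kl} and Proposition \ref{prop:compare}(1), $\delta_i^2=\delta_i'^2$ is the anomaly of $\C_i$.

A balanced braided equivalence between categories of the form $\prod_i\Ind(\C_i)$ permutes the simple summands of the unit and preserves dualisable objects. It thus amounts to a bijection of indexing sets and a family of ribbon equivalences. So $Z\mapsto(\C_i,\delta_i)$ is a functor between the two 2-groupoids in question. It is essentially surjective by Theorem \ref{thm:kl}, and essentially surjective on hom groupoids by Proposition \ref{prop:compare}(2).

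An isomorphism between two equivalences of representations is a monoidal natural isomorphism which also intertwines $\varphi_\Delta$ and $\varphi_\kappa$. The last condition is automatic, since these maps are uniquely determined by $\varphi_m$ and $\varphi_u$. So the functor is bijective on 2-morphisms, and is an equivalence. In particular $Z$ is equivalent to the theory $\KL$ of its own family.

(2) Adding up weights gives a symmetric monoidal functor $\B\to\B^{\mathrm{sig}}$ which is the identity on objects and 1-morphisms. A representation of $\B^{\mathrm{sig}}$ sends the empty bordism of weight $1$ to a scalar $\delta$, and its pullback sends $z$ to $\delta$. Conversely, suppose a representation of $\B$ sends $z$ to $\delta$. Its value on a 2-morphism then depends only on the bordism and its total weight, and it extends uniquely to $\B^{\mathrm{sig}}$ with the empty bordism of weight $n$ sent to $\delta^n$. For fixed $\delta$, the naturality conditions on equivalences are the same for both bicategories. The claim now follows from (1).

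(3) Representations of $\B^{\mathrm{or}}$ are the representations of $\B^{\mathrm{sig}}$ with $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA:targets}]
The subbicategory $\Bimod\subset\Pres$ is full, and every theory $\KL$ takes values in it.

Ind-completion embeds finitely cocomplete linear categories in $\Pres$, with right exact functors becoming the functors which preserve compact objects. Taking presheaves embeds Cauchy-complete linear categories in $\Pres$, with linear functors becoming the functors which preserve compact projective objects. Both images are symmetric monoidal subbicategories, containing all equivalences between their objects and all 2-morphisms between their 1-morphisms. So we need only decide when $m,u,\Delta,\kappa$ lie in them.

The functors $m,\Delta,\kappa$ have cocontinuous right adjoints, so they preserve both kinds of object. The functor $u$ preserves compact objects exactly when $\one=\bigoplus_i\one_i$ is compact, that is, when $I$ is finite. In that case the compact objects of $Z(S^1)$ form the finite category $\bigoplus_i\C_i$. It preserves compact projective objects exactly when, in addition, each $\one_i$ is projective. This holds if and only if each $\C_i$ is semisimple.
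\end{proof}

\begin{rk}
A 0-handle would make $\kappa$ right adjoint to $u$, and so would force $\one$ to be compact projective. This locates the restriction to finite sums of semisimple categories in \cite{BDSV15,Lim}. By Theorem \ref{thmA:circle}, the finiteness, rigidity and modularity of each summand are already forced by the other handles.
\end{rk}

\begin{thebibliography}{DGGPR22}

\bibitem[BDSV14]{BDSV14} B. Bartlett, C. L. Douglas, C. J. Schommer-Pries and J. Vicary. \emph{Extended 3-dimensional bordism as the theory of modular objects}. arXiv:1411.0945.

\bibitem[BDSV15]{BDSV15} B. Bartlett, C. L. Douglas, C. J. Schommer-Pries and J. Vicary. \emph{Modular categories as representations of the 3-dimensional bordism 2-category}. arXiv:1509.06811.

\bibitem[BJS21]{BJS} A. Brochier, D. Jordan and N. Snyder. \emph{On dualizability of braided tensor categories}. Compos. Math. 157 (2021).

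\bibitem[BW22]{BW} A. Brochier and L. Woike. \emph{A classification of modular functors via factorization homology}. arXiv:2212.11259.

\bibitem[DM82]{DM} P. Deligne and J. S. Milne. \emph{Tannakian categories}. In Lecture Notes in Math. 900, Springer, 1982.

\bibitem[DR21]{DR21} M. De Renzi. \emph{Extended TQFTs from non-semisimple modular categories}. arXiv:2103.04724.

\bibitem[DR26]{DR26} M. De Renzi. \emph{On the relation between non-semisimple TQFTs}. arXiv:2609.31449.

\bibitem[DGGPR22]{DGGPR} M. De Renzi, A. M. Gainutdinov, N. Geer, B. Patureau-Mirand and I. Runkel. \emph{3-dimensional TQFTs from non-semisimple modular categories}. Selecta Math. 28 (2022), article 42.

\bibitem[EGNO15]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik. \emph{Tensor categories}. Amer. Math. Soc., 2015.

\bibitem[FM12]{FM} B. Farb and D. Margalit. \emph{A primer on mapping class groups}. Princeton Univ. Press, 2012.

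\bibitem[HS19]{HS} L. W. Hansen and M. Shulman. \emph{Constructing symmetric monoidal bicategories functorially}. arXiv:1910.09240.

\bibitem[HR24]{HR} A. Hofer and I. Runkel. \emph{Modular functors from non-semisimple 3d TFTs}. arXiv:2405.18038.

\bibitem[Kan24]{Kan} R. Kanda. \emph{Module-theoretic approach to dualizable Grothendieck categories}. Preprint, 2024.

\bibitem[KL01]{KL} T. Kerler and V. Lyubashenko. \emph{Non-semisimple topological quantum field theories for 3-manifolds with corners}. Lecture Notes in Math. 1765, Springer, 2001.

\bibitem[Koc04]{Koc} J. Kock. \emph{Frobenius algebras and 2D topological quantum field theories}. Cambridge Univ. Press, 2004.

\bibitem[Lag25]{Lag} T. Lagiotis. \emph{Non-compact 3d TQFT and non-semisimplicity}. arXiv:2512.23698.

\bibitem[Lim26a]{Lim} G. Lim. \emph{All once-extended 3D TQFTs are Reshetikhin--Turaev theories}. arXiv:2608.26068.

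\bibitem[Lim26b]{LimHalf} G. Lim. \emph{The half-signature extension of the 3D bordism bicategory and its representations}. arXiv:2608.25680.

\bibitem[Lur09]{Lur} J. Lurie. \emph{On the classification of topological field theories}. In Current Developments in Mathematics 2008, Int. Press, 2009.

\bibitem[Lyu95]{Lyu} V. Lyubashenko. \emph{Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity}. Comm. Math. Phys. 172 (1995).

\bibitem[Mil65]{Mil} J. Milnor. \emph{Lectures on the h-cobordism theorem}. Princeton Univ. Press, 1965.

\bibitem[Oht02]{Oht} T. Ohtsuki (ed.). \emph{Problems on invariants of knots and 3-manifolds}. Geom. Topol. Monogr. 4 (2002).

\bibitem[SP14]{SP} C. J. Schommer-Pries. \emph{The classification of two-dimensional extended topological field theories}. arXiv:1112.1000v2.

\bibitem[Shi19]{Shi} K. Shimizu. \emph{Non-degeneracy conditions for braided finite tensor categories}. Adv. Math. 355 (2019).

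\bibitem[Ste23]{Ste} G. Stefanich. \emph{Classification of fully dualizable linear categories}. arXiv:2307.16337.

\bibitem[Woi25]{Woi} L. Woike. \emph{Reflection equivariance and the Heisenberg picture for spaces of conformal blocks}. Preprint, 2025.

\end{thebibliography}

\end{document}
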